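\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
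\newcommand{\sX}{\mathsf X}
\newcommand{\sP}{\mathsf P}
\newcommand{\sm}{\mathsf m}
\newcommand{\sz}{\mathsf z}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\title{Ginibre Statistics for Perturbed Berezin--Toeplitz Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that, in complex dimension at least two, the eigenvalues of a Berezin--Toeplitz operator with a small Gaussian perturbation have the local statistics of the complex Ginibre ensemble. This holds at every regular value of the symbol where H\"ormander's bracket condition is satisfied, and the coupling constant may be smaller than any given power of the semiclassical parameter. The same limit is obtained for non-Gaussian perturbations with smooth densities.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes the spectrum of a randomly perturbed Berezin--Toeplitz operator at the scale of individual eigenvalues. The starting point is Oltman's probabilistic Weyl law \cite{Oltman}. It says that if $f$ is a complex function on a quantizable K\"ahler manifold of dimension $d$, then after a small random perturbation the eigenvalues of $T_Nf$ are distributed according to the push-forward of the Liouville measure by $f$. Laws of this kind go back to Hager \cite{Hager} and Hager--Sj\"ostrand \cite{HS}, and on tori to Christiansen--Zworski \cite{CZ} and Vogel \cite{Vogel}. Recent extensions are due to No\"el \cite{Noel} and Bertoni \cite{Bertoni}.

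A Weyl law does not say how neighboring eigenvalues interact. For pseudodifferential operators in dimension one this was settled by Nonnenmacher and Vogel \cite{NV}, after a computation of the pair correlation by Vogel \cite{Vogel2}. They found a limit which is \emph{not} the Ginibre process of random matrix theory. It is the zero set of a determinant of Gaussian analytic functions, and it depends on the symbol through the finitely many points of the energy shell $f^{-1}(z)$. As far as we know, the local statistics have not been determined in any dimension $d\ge2$.

We show that for $d\geq 2$ the dependence on the symbol disappears, and the limit is the Ginibre process.

\begin{theorem}[\textbf{Ginibre Statistics}]\label{thm:intro}
Let $X$ be a quantizable K\"ahler manifold of dimension $d\ge2$. There is a residual set of $f\in C^\infty(X;\C)$ with the following property. Let $z\in f(X)$ be any regular value of $f$, let $\varrho(z)$ be the density at $z$ of the push-forward of the Liouville measure, and let $\cG$ have independent standard complex Gaussian entries. If $N^{-M}\le\delta=o(N^{-d/2})$ for some $M$, then
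\[
\big(\pi\varrho(z)(N/2\pi)^d\big)^{1/2}\,\big(\Spec(T_Nf+\delta\cG)-z\big)
\]
converges in distribution to the Ginibre point process as $N\to\infty$.
\end{theorem}

The upper bound on $\delta$ says only that $\|\delta\cG\|\to0$. The genericity assumption stands for an explicit bracket condition, given in Definition \ref{def:bulk}. For example, identify $X=\C\mathbb P^1\times\C\mathbb P^1$ with a product of unit spheres with coordinates $x,y$, and take
\[
f=(x_1+ix_2)+(y_1+iy_2).
\]
Then $T_Nf$ is a multiple of a ladder operator for the total spin, so its only eigenvalue is $0$. The critical values of $f$ have modulus $0$ or $2$, and $\re f$, $\im f$ generate $\mathfrak{su}(2)$ under the Poisson bracket. So the condition holds whenever $0<|z|<2$. A perturbation of size $N^{-100}$ therefore produces the Ginibre process near each such $z$.

In random matrix theory, the closest result is that of Maltsev and Osman \cite{MO}. They prove Ginibre statistics for $n\times n$ matrices $A+\delta\cG$ when $n\delta^2\ge n^{-1/2+\e}$ and $A$ obeys local laws modeled on matrices with independent entries. For $n\delta^2$ of order one, see Zhang \cite{Zhang} and Afanasiev--Shcherbina--Shcherbina \cite{ASS}. These results do not apply here: the noise is much weaker, and $T_Nf$ does not obey those local laws. The reduction of \cite{NV} to a matrix of bounded size does not apply either. There are about $N^{d-1}$ quasimodes, and the bracket $\{\re f,\im f\}$ typically changes sign along the energy shell, so the left and right quasimodes are not microlocally separated.

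The proof has two parts. The first is a criterion for Ginibre statistics of $A+\delta\cG$, for an arbitrary matrix $A$, in terms of the overlap between its left and right singular vectors (Theorem \ref{thm:criterion}). As in \cite{MO}, and in Han's work on band matrices \cite{Han}, we start from a partial Schur decomposition and a duality formula. We then evaluate the integrals in coordinates adapted to the graph of $A-z$, which removes the need for a local law.

The second part verifies the criterion. Its main step is to write
\[
1=(T_Nf-z)B_1+B_2(T_Nf-z)+\cO(N^{-M}),\qquad \|B_1\|+\|B_2\|=o(N).
\]
For this we lift to a free nilpotent Lie algebra, following the idea of Rothschild and Stein \cite{RS}, and use an ideal-theoretic argument in the spirit of Kohn \cite{Kohn}. The eigenvalue spacing is $N^{-d/2}$, and the bound $o(N)$ is what we need when $d\ge2$.

\smallsection{Outline of Paper} Section \ref{s:main} states the main results, Theorems \ref{thm:main} and \ref{thm:general}. Section \ref{s:toeplitz} recalls the Toeplitz calculus and proves a trace bound. Section \ref{s:division} constructs $B_1$ and $B_2$, and Section \ref{s:overlap} uses them to estimate the overlap of singular vectors. Section \ref{s:setup} states the criterion and derives a formula for the correlation functions. Section \ref{s:limit} takes the limit and proves Theorem \ref{thm:main}. Section \ref{s:general} treats non-Gaussian perturbations and deduces Theorem \ref{thm:intro}.

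\smallsection{Notation} The positive constants $c,C$ are independent of $N$ and may change from line to line, and $a\lesssim b$ means $a\le Cb$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For operators, $\cO(\cdot)$ refers to the first norm, while $\cO_2(\cdot)$ and $o_2(\cdot)$ refer to the second. We put $\ad_AY=[A,Y]$. Throughout, $N$ is large.

\section{Main Result}\label{s:main}

Let $X$ be a compact connected K\"ahler manifold of complex dimension $d$, and let $L$ be a Hermitian holomorphic line bundle whose curvature gives the K\"ahler form. Let $\mu_d$ be the Liouville measure and $n=\dim H^0(X,L^N)\asymp N^d$. For $a\in C^\infty(X;\C)$, the operator $T_Na$ is the compression of multiplication by $a$ to $H^0(X,L^N)$. As in \cite{Oltman}, $f\in S(1)$ means that $f\sim\sum_jN^{-j}f_j$ in $C^\infty(X;\C)$.

\begin{defi}[\textbf{Bulk Values}]\label{def:bulk}
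A point $z\in f_0(X)$ is a bulk value of $f\in S(1)$ if, at every point of $f_0^{-1}(z)$,
\begin{enumerate}
\item the differentials of $\re f_0$ and $\im f_0$ are linearly independent;
\item some iterated Poisson bracket of $\re f_0$ and $\im f_0$, of length at least two, is nonzero.
\end{enumerate}
\end{defi}

The bulk values form an open set, on which $(f_0)_*\mu_d$ has a smooth positive density $\varrho$. We put
\[
s_N(z)=\big(\pi\varrho(z)(N/2\pi)^d\big)^{1/2}.
\]

\begin{defi}[\textbf{$\cG$ and $\cW$}]\label{def:random}
Fix any orthonormal basis of $H^0(X,L^N)$. The matrix $\cG$ has independent standard complex Gaussian entries. The entries of $\cW$ are independent copies of a fixed complex random variable $\xi$ with $\E\xi=\E\xi^2=0$ and $\E|\xi|^2=1$. We assume that $\xi$ has a smooth density $u$ such that
\[
\int_{\{u>0\}}\big(|x|+|\partial^\alpha u|/u\big)^p\,u\dd x<\infty\qquad\text{for all $\alpha$ and all $p\geq1$.}
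\]
\end{defi}

The Ginibre process is the point process on $\C$ with correlation functions
\begin{equation}\label{eq:gin}
\det\big(\pi^{-1}e^{z_i\bar z_j-|z_i|^2/2-|z_j|^2/2}\big)_{i,j=1}^k,\qquad k\geq1.
\end{equation}
Its counting variables are determined by their moments. So locally uniform convergence of all correlation functions to \eqref{eq:gin} implies convergence in distribution.

\begin{theorem}[\textbf{Main Theorem}]\label{thm:main}
Let $d\ge2$ and $f\in S(1)$, and let $z_N$ stay in a compact set of bulk values. Suppose that $N^{-M}\le\delta=o(N^{-d/2})$ for some $M$. Then, for each $k$, the $k$-point correlation function of
\[
s_N(z_N)\big(\Spec(T_Nf+\delta\cG)-z_N\big)
\]
converges to \eqref{eq:gin}, locally uniformly on $\C^k$.
\end{theorem}

The case $k=1$ is a pointwise Weyl law: the mean density of eigenvalues is $(N/2\pi)^d(\varrho(z)+o(1))$, locally uniformly on the set of bulk values.

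\begin{theorem}[\textbf{General Perturbations}]\label{thm:general}
Let $d$, $f$, $z_N$ be as in Theorem \ref{thm:main}, and let $N^{-M}\le\delta\le N^{-d/2-1}$. Then $s_N(z_N)(\Spec(T_Nf+\delta\cW)-z_N)$ converges in distribution to the Ginibre process.
\end{theorem}

\begin{rem}
The bracket condition cannot simply be dropped. For $f=x_3+iy_3$ on $\C\mathbb P^1\times\C\mathbb P^1$, the operator $T_Nf$ is normal and its spectrum lies on a square lattice of spacing $2/(N+2)$. If $\delta=o(N^{-2})$, the perturbed eigenvalues stay within $o(N^{-1})$ of this lattice with probability tending to one.
\end{rem}

\begin{rem}
The range in Theorem \ref{thm:general} contains the value $\delta=N^{-d}$ used for general perturbations in \cite{Oltman}. Discrete entry distributions are not covered, and neither are coupling constants of size $\cO(N^{-\infty})$.
\end{rem}

\section{Review of the Toeplitz Calculus and a Trace Bound}\label{s:toeplitz}

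We need only the standard calculus; see \cite{Charles,Floch}.

\begin{prop}[\textbf{Toeplitz Calculus}]\label{p:calc}
We have $(T_Na)^*=T_N\bar a$, $\|T_Na\|\le\sup|a|$, and
\[
\Tr T_Na=(N/2\pi)^d\int_X a\dd\mu_d+\cO(N^{d-1}\sup|a|).
\]
There are bidifferential operators $C_j$ such that, for each $M$ and some $r=r(M)$,
\[
T_Na\,T_Nb=\sum_{j<M}N^{-j}T_NC_j(a,b)+\cO(N^{-M}\|a\|_{C^r}\|b\|_{C^r}).
\]
Here $C_0(a,b)=ab$ and $i(C_1(a,b)-C_1(b,a))=\{a,b\}$.
\end{prop}

The last formula fixes our sign convention. The dependence of the remainder on $C^r$ norms follows from the expansion for fixed symbols by the uniform boundedness principle.

Fix a compact set $\cK$ of bulk values. All estimates through Section \ref{s:overlap} are uniform in $z\in\cK$. Write
\[
A=T_Nf-z=P+iQ,\qquad f_0-z=p+iq,
\]
with $P,Q$ self-adjoint and $p,q$ real. Let $\Omega$ be the preimage under $f_0$ of a small neighborhood of $\cK$, and let $\zeta\in C_0^\infty(\Omega;[0,1])$ equal $1$ near $f_0^{-1}(\cK)$.

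Count $p$ and $q$ as brackets of length one. By compactness there is $k_0\geq2$ such that the sum of the squares of the brackets of $p,q$ of length at most $k_0$ is bounded below on $X$. We put
\[
\kappa=1/(2k_0).
\]
For $a\in C_0^\infty(\Omega)$, let $\langle a\rangle$ be the supremum of the density of $(f_0)_*(|a|\mu_d)$.

The next lemma counts states in a window of size $\lambda$, which may be far smaller than $N^{-1/2}$.

\begin{lemma}[\textbf{Trace Bound}]\label{l:wegner}
Let $R_\lambda=(i+P/\lambda)^{-1}(i+Q/\lambda)^{-1}$. There are $c,r>0$ such that for $\lambda\ge N^{\kappa-1}$ and $a\in C_0^\infty(\Omega)$,
\[
\|R_\lambda\|_2^2\lesssim\lambda^2N^d,\qquad
\|(T_Na)R_\lambda\|_2^2\lesssim\lambda^2N^d\big(\langle a^2\rangle+N^{-c}\|a\|_{C^r}^2\big).
\]
\end{lemma}

\begin{proof}
Put $U=e^{itQ}e^{isP}$, $\ell=|(s,t)|$ and $\omega(a)=\Tr(U\,T_Na)$. We first show that
\begin{equation}\label{eq:nonstat}
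|\omega(a)|\lesssim N^d\ell^{-3}\|a\|_{C^r}\qquad\text{for }1\le\ell\le N^{1-\kappa/2}.
\end{equation}
Choose finitely many real functions $u_j$ whose differentials span every cotangent space, and put $v_j=\{u_j,sp+tq\}/\ell$. Since $dp$ and $dq$ are independent, $\sum v_j^2\ge c$ on $\Omega$. So $a=\sum v_ja_j$ with $a_j=av_j/\sum_i v_i^2$.

Expand $U^{-1}(T_Nu_j)U$ in iterated commutators. Each one gains a factor $\ell/N\le N^{-\kappa/2}$, so for every $M$
\[
U^{-1}(T_Nu_j)U=T_N\big(u_j+(\ell/N)v_j+(\ell/N)^2w_j\big)+\cO(N^{-M}),
\]
with $w_j$ bounded in $C^\infty$. By cyclicity of the trace,
\[
\Tr U\big(U^{-1}(T_Nu_j)U\,T_Na_j-T_Na_j\,T_Nu_j\big)=0.
\]
Multiply by $N/\ell$, sum over $j$, and use Proposition \ref{p:calc}. Up to an arbitrarily small power of $N$ times a $C^r$ norm of $a$, this gives
\[
\omega(a)=(\ell^{-1}+\ell/N)\,\omega(a').
\]
Here $a'$ is obtained from $a$ by a differential operator with coefficients bounded in $C^\infty(\overline\Omega)$. Since $\ell^{-1}+\ell/N\le2\ell^{-\kappa/2}$, finitely many iterations prove \eqref{eq:nonstat}.

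The integral $\omega_0(a)=(N/2\pi)^d\int ae^{i(sp+tq)}\dd\mu_d$ also obeys \eqref{eq:nonstat}, by non-stationary phase. Duhamel's formula gives $e^{isP}=T_N(e^{isp})+\cO(N^{-1}(1+|s|)^C)$, and similarly for $Q$. Hence
\[
|\omega(a)-\omega_0(a)|\lesssim N^d\|a\|_{C^r}\min\big(N^{-1}(1+\ell)^C,(1+\ell)^{-3}\big),\qquad\ell\le N^{1-\kappa/2}.
\]
Put $F_P=(1+P^2/\lambda^2)^{-1}=\frac\lambda2\int e^{-\lambda|s|+isP}\dd s$, and define $F_Q$ likewise. The region $\ell>N^{1-\kappa/2}$ contributes $\cO(N^{-\infty})$ to the integral for $F_QF_P$. Therefore
\begin{equation}\label{eq:FF}
\begin{split}
|\Tr F_QF_PT_Na|&\lesssim N^d\int\frac{|a|\dd\mu_d}{(1+p^2/\lambda^2)(1+q^2/\lambda^2)}+\lambda^2N^{d-c}\|a\|_{C^r}\\
&\lesssim\lambda^2N^d\big(\langle a\rangle+N^{-c}\|a\|_{C^r}\big).
\end{split}
\end{equation}

With $a_*=(1-\zeta)/(p^2+q^2)$ we have $1=T_N\zeta+P^2T_Na_*+(T_Na_*)Q^2+\cO(N^{-1})$. Inserting this between $F_P$ and $F_Q$ gives
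\[
\|R_\lambda\|_2^2=\Tr F_PF_Q\lesssim\lambda^2N^d+N^{d/2-1}\|R_\lambda\|_2,
\]
which proves the first bound.

For the second, replace $(T_Na)^*T_Na$ by $T_N|a|^2$ in $\Tr R_\lambda^*(T_Na)^*(T_Na)R_\lambda$, and commute it past $(i+P/\lambda)^{-1}$. This yields $\Tr F_QF_PT_N|a|^2$, with an error $\cO((N^{-1}+(N\lambda)^{-1})\|a\|_{C^r}^2\|R_\lambda\|_2^2)$. Now apply \eqref{eq:FF}.
\end{proof}

\begin{lemma}[\textbf{The Degenerate Set}]\label{l:sublevel}
Let $b=-2\{p,q\}$. Then $\langle\zeta^2\beta^2/(b^2+\beta^2)\rangle\lesssim\beta^c$ for $0<\beta<1$.
\end{lemma}

\begin{proof}
Let $x\in\overline\Omega$. Suppose that the restriction of $b$ to the fiber of $f_0$ through $x$ is flat at $x$. Then, as a formal power series at $x$, $b$ lies in the ideal generated by $p-p(x)$ and $q-q(x)$. By the Leibniz rule so do all longer brackets, contrary to Definition \ref{def:bulk}.

So in local coordinates $(p,q,y)$, some directional derivative of $b$ in $y$, of some order $j\geq0$, does not vanish near $x$. By the one-dimensional sublevel set estimate and compactness, $\{|b|\le\beta^{1/2}\}$ has measure $\cO(\beta^c)$ in each fiber. Outside this set the function in the statement is at most $\beta$.
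\end{proof}

\section{Dividing by $T_Nf-z$}\label{s:division}

Fix a large $M$. We call a pair $B=(B_1,B_2)$ a \emph{quotient} of an operator $Y$ if
\[
Y=AB_1+B_2A+\cO(N^{-M}).
\]
Norms and traces of a pair are the sums of those of its members. We call $Y$ \emph{tame} if $\|\ad_A^jY\|\le C_jN^{-j(1-\kappa/2)}$ for all $j\ge0$. The identity is tame.

\begin{prop}[\textbf{Division}]\label{p:division}
Let $Y$ be tame and $0<\e\le\kappa$.
\begin{enumerate}
\item $Y$ has a quotient with $\|B\|\lesssim N^{1-\kappa}$ and $\|B\|_2\lesssim N^{d/2+\e}$.
\item $YA^*$ has a quotient with $\|B\|\lesssim N^\e$.
\item Let $\theta\ge N^{-\kappa/2}$, and suppose that $\|Y(T_N\zeta)R_\lambda\|_2\lesssim\theta\lambda N^{d/2}$ for all $\lambda\ge N^{\kappa-1}$. Then $Y$ has a quotient $B'+B''$ with $\|B'\|_2\lesssim\theta N^{d/2+\e}$ and $\|B''\|\lesssim N^\e$.
\end{enumerate}
\end{prop}

The proof uses a calculus for functions of $P$, $Q$ and their commutators. Let $\mathcal F=\bigoplus_{j\geq1}\mathcal F_j$ be the free real Lie algebra on $v_1,v_2$, graded by length. Give the self-adjoint operators the bracket $i[\cdot,\cdot]$. For $N^{\kappa-1}\le\lambda\le1$, let $\pi=\pi_\lambda$ be the homomorphism with $\pi(v_1)=P/\lambda$ and $\pi(v_2)=Q/\lambda$. By Proposition \ref{p:calc},
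\[
\|\pi(\xi)\|\le C_jN(N\lambda)^{-j}|\xi|\le C_jN^{1-j\kappa}|\xi|,\qquad\xi\in\mathcal F_j.
\]
Choose $j_0$ with $j_0\kappa\ge M+11$. Let $\fg$ be the nilpotent quotient of $\mathcal F$ by the brackets of length greater than $j_0$, identified with $\bigoplus_{j\le j_0}\mathcal F_j$. On $\fg$, the map $\pi$ preserves brackets up to $\cO(N^{-M-10})$.

Elements of $\fg$ are linear functions on $\fg^*$, which has the Poisson bracket $\{v,\chi\}(x)=\langle x,[v,d\chi(x)]\rangle$. Put $h=N^{-\e/2}$. If $\chi$ is compactly supported and has sufficiently many derivatives, write $\chi(x)=\int_\fg\hat\chi(\xi)e^{i\langle x,\xi\rangle}\dd\xi$ and define, as in \cite{Anderson},
\[
\Op_\lambda(\chi)=\int_\fg\hat\chi(\xi)e^{ih\pi(\xi)}\dd\xi=\cO(1).
\]

\begin{lemma}[\textbf{Products and Commutators}]\label{l:op}
Let $v\in\fg\otimes\C$. There is a differential operator $\mathcal R_v$, with coefficients polynomial in $x$ and $h$, such that modulo $\cO(N^{-M-10})$
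\[
h\pi(v)\Op_\lambda(\chi)=\Op_\lambda(v\chi+h\mathcal R_v\chi),\qquad i[\pi(v),\Op_\lambda(\chi)]=\Op_\lambda(\{v,\chi\}).
\]
\end{lemma}

\begin{proof}
We may take $v$ real. Let $U(\xi)=e^{ih\pi(\xi)}$, and let $\equiv$ denote equality modulo $\cO(N^{-M-10}(1+|\xi|)^C)$. Duhamel's formula gives $U(r\xi)\pi(v)U(-r\xi)\equiv\pi(e^{rh\ad_\xi}v)$ for $0\le r\le1$. Integrating in $r$, we find the derivative of $U$ in the direction $v$:
\[
\partial_vU\equiv ih\,\pi\big(\varphi(h\ad_\xi)v\big)U,\qquad\varphi(t)=(e^t-1)/t.
\]
Since $\ad_\xi$ is nilpotent, $w=\varphi(h\ad_\xi)^{-1}v$ is a polynomial in $h\xi$ with constant term $v$. We obtain
\[
h\pi(v)U\equiv-i\partial_wU,\qquad i[\pi(v),U]\equiv\partial_{[v,\xi]}U.
\]
Multiply by $\hat\chi$ and integrate by parts. To identify the resulting symbols, note that on $e^{i\langle x,\xi\rangle}$ the operator $-i\partial_w$ is multiplication by $\langle x,w\rangle$, and $\partial_{[v,\xi]}$ acts as $\{v,\cdot\}$.
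\end{proof}

Let $\sz=v_1+iv_2$, so that $\pi(\sz)=A/\lambda$. Write $\mathcal C^r=C_0^r(\fg^*\setminus\{0\})$.

\begin{lemma}[\textbf{Classical Division}]\label{l:classical}
For each $r$ there is $r'$ such that every $\chi\in\mathcal C^{r'}$ equals $\sz\psi_1+\{\sz,\psi_2\}$ for some $\psi_1,\psi_2\in\mathcal C^r$.
\end{lemma}

\begin{proof}
Put $\mathsf H=\{\sz,\cdot\}$. Let $\mathcal I$ be the set of complex polynomials $u$ on $\fg^*$ such that $u\,\mathcal C^{r'}\subset\sz\,\mathcal C^r+\mathsf H\,\mathcal C^r$ for some $r'$. This is an ideal containing $\sz$. It is stable under $\mathsf H$, because $(\mathsf Hu)\chi=\mathsf H(u\chi)-u\mathsf H\chi$.

The radical $\sqrt{\mathcal I}$ is then stable under $\mathsf H$ as well. Indeed, if $u^l\in\mathcal I$, then $u^{l-j}(\mathsf Hu)^{2j-1}\in\mathcal I$ for $1\le j\le l$, by induction on $j$.

The radical is also stable under complex conjugation. If $u\in\mathcal I$, then $\bar u^l/u$, extended by zero, is of class $C^{l-2}$. So $\bar u^l=u\cdot(\bar u^l/u)$ lies in $\mathcal I$ for large $l$.

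Thus $\sqrt{\mathcal I}$ contains $v_1,v_2$ and is stable under $\{v_1,\cdot\}$ and $\{v_2,\cdot\}$. So it contains every linear function, and $|x|^{2l}\in\mathcal I$ for some $l$. This polynomial has no zero on the support of $\chi$, and the lemma follows.
\end{proof}

\begin{lemma}[\textbf{Partition of Unity}]\label{l:partition}
There is $\chi_1\in C_0^\infty(\fg^*\setminus\{0\})$ such that $1=\sum_\lambda\Op_\lambda(\chi_1)+\cO(N^{-M})$. The sum is over dyadic $\lambda\in[2N^{\kappa-1},1]$.
\end{lemma}

\begin{proof}
Let $\chi_0\in C_0^\infty(\fg^*)$ equal $1$ near $0$. Let $\vartheta$ be the transpose of the map which multiplies $\mathcal F_j$ by $2^j$. Then $\Op_{\lambda/2}(\chi_0)=\Op_\lambda(\chi_0\circ\vartheta)$. For $\chi_1=\chi_0-\chi_0\circ\vartheta$, the sum telescopes to $\Op_1(\chi_0)-\Op_{\lambda_0}(\chi_0)$, where $N^{\kappa-1}\le\lambda_0<2N^{\kappa-1}$.

Since $\|\pi_1(\xi)\|\lesssim|\xi|$, Taylor expansion of the exponential gives $\Op_1(\chi_0)=1+\cO(h^\infty)$.

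For the other term, let $v$ run over the brackets of $v_1,v_2$ of lengths $j\le k_0$, and put $F_v=N^{-1}(N\lambda_0)^j\pi_{\lambda_0}(v)$. Up to $\cO(N^{-1})$, these operators quantize the brackets of $p,q$. So $\sum F_v^2\ge c$. As $(N\lambda_0)^j\lesssim N^{1/2}$, Lemma \ref{l:op} gives, for every $\chi\in C_0^\infty(\fg^*)$,
\[
\|\Op_{\lambda_0}(\chi)\|\lesssim\sum_v\|F_v\Op_{\lambda_0}(\chi)\|\lesssim N^{-1/2}h^{-1}\sum_v\|\Op_{\lambda_0}(v\chi+h\mathcal R_v\chi)\|+N^{-M}.
\]
Iterating, $\Op_{\lambda_0}(\chi_0)=\cO(N^{-M})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:division}]
Let $\chi=\sz\psi_1+\{\sz,\psi_2\}$ and $\psi=h\psi_1+i\psi_2$. By Lemma \ref{l:op}, modulo $\cO(N^{-M-10})$,
\begin{align*}
Y\Op_\lambda(\chi)={}&\lambda^{-1}AY\Op_\lambda(\psi)-i\lambda^{-1}Y\Op_\lambda(\psi_2)A\\
&-hY\Op_\lambda(\mathcal R_\sz\psi_1)-\lambda^{-1}[A,Y]\Op_\lambda(\psi).
\end{align*}
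The operator $(h\lambda)^{-1}[A,Y]$ is tame. So the second line is $h$ times a sum of terms of the same form as the left side. By Lemma \ref{l:classical} we may iterate any fixed number of times, starting from a smooth $\chi$ supported away from $0$. We stop when the remainder is $\cO(N^{-M-10})$. The members of the resulting quotient of $Y\Op_\lambda(\chi)$ are bounded linear combinations of
\begin{equation}\label{eq:terms}
\lambda^{-1-j}(\ad_A^jY)\Op_\lambda(\chi'),\qquad j\ge0.
\end{equation}
Here $(j,\chi')$ runs over a finite set independent of $N$ and $\lambda$, and $\chi'$ has as many derivatives as we like.

Each term \eqref{eq:terms} is $\cO(\lambda^{-1})$. By Lemma \ref{l:op}, the operator $(i+hQ/\lambda)(i+hP/\lambda)\Op_\lambda(\chi')$ is bounded. That is,
\begin{equation}\label{eq:factor}
\Op_\lambda(\chi')=R_{\lambda/h}\,\cO(1).
\end{equation}
By Lemma \ref{l:wegner}, the term \eqref{eq:terms} is therefore $\cO_2(h^{-1}N^{d/2-j\kappa/2})$. Summing over the $\cO(\log N)$ dyadic scales of Lemma \ref{l:partition} proves (1).

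For (2), write $YA^*\Op_\lambda(\chi_1)$ as $(\lambda/h)Y\Op_\lambda(\bar\sz\chi_1+h\mathcal R_{\bar\sz}\chi_1)$. Each scale then contributes $\cO(h^{-1})$ to the quotient.

For (3), put the terms with $j\ge1$ into $B'$. Split a term with $j=0$ as
\[
\lambda^{-1}Y(T_N\zeta)\Op_\lambda(\chi')+\lambda^{-1}Y\,T_N(1-\zeta)\Op_\lambda(\chi').
\]
The first part is $\cO_2(\theta h^{-1}N^{d/2})$ by \eqref{eq:factor}, and goes into $B'$. Since $T_N(1-\zeta)=\cO(1)A+\cO(N^{-1})$ and $A\Op_\lambda(\chi')=\cO(\lambda/h)$, the second part is $\cO(h^{-1})$. It goes into $B''$.
\end{proof}

\section{Bounds on the Overlap of Singular Vectors}\label{s:overlap}

\begin{defi}[\textbf{The Overlap}]\label{def:overlap}
For any square matrix $A$ and $\eta>0$, put
\begin{gather*}
H=(A^*A+\eta^2)^{-1},\qquad\tilde H=(AA^*+\eta^2)^{-1},\qquad\Pi=\eta^2H,\qquad\tilde\Pi=\eta^2\tilde H,\\
E=HA^*=A^*\tilde H,\qquad K=AH^{1/2}=\tilde H^{1/2}A,\qquad\cD[Y]=\eta\tilde H^{1/2}YH^{1/2},\\
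m=\Tr\Pi,\qquad\nu=\|\Pi\|_2,\qquad\sigma=\|\cD[1]\|_2^2,\qquad\tau=\Tr\Pi E.
\end{gather*}
\end{defi}

The operators $\Pi$ and $\tilde\Pi$ are smoothed projectors onto the right and left singular vectors with singular value below $\eta$. The operator $\cD[1]=\eta^{-1}\tilde\Pi^{1/2}\Pi^{1/2}$ measures their overlap. Up to normalization, the four numbers also appear in \cite{MO}.

We have $\|K\|\le1$, $EA=1-\Pi$, $AE=1-\tilde\Pi$, and
\begin{equation}\label{eq:basic}
\cD[AB_1+B_2A]=KB_1\Pi^{1/2}+\tilde\Pi^{1/2}B_2K,\qquad m\geq\nu^2\ge\Tr\Pi\tilde\Pi=\eta^2\sigma.
\end{equation}
For any matrix $g$, put $J=AA^*g-gA^*A=\tilde H^{-1}g-gH^{-1}$. Then
\begin{equation}\label{eq:ward}
\Tr\cD[1]^*\cD[J]=\Tr g(\Pi-\tilde\Pi)=\Tr E[g,A],\qquad\Tr\Pi EJ=0.
\end{equation}
The last identity holds because $\Pi EAA^*=A^*A\Pi E$. We return to $A=T_Nf-z$ and choose $g$ so that $J$ can replace the identity operator.

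\begin{lemma}[\textbf{Choice of $g$}]\label{l:g}
For each sufficiently small $\e>0$ there are $c>0$ and an operator $g$, independent of $z$, with $\|g\|\le N^{1+\e}$ and the following properties for every $M$.
\begin{enumerate}
\item $1-J$ has a quotient $B'+B''$ with $\|B'\|_2\lesssim N^{d/2-c}$ and $\|B''\|\lesssim N^\e$.
\item $[g,A]$ has a quotient $B^\sharp$ with $\|B^\sharp\|_2\lesssim N^{d/2+\e}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\mathsf C=N[A,A^*]=T_Nb+\cO(N^{-1})$ is self-adjoint and independent of $z$. Put
\[
\beta=N^{-\e/4},\qquad g=N(\mathsf C+i\beta)^{-1},\qquad Y_0=i\beta(\mathsf C+i\beta)^{-1}.
\]
By the resolvent identity, any $j$-fold commutator of $Y_0$ with $A$ and $A^*$ is $\cO((N\beta)^{-j})$. So $Y_0$, $\beta^2[A,g]$ and $N\beta^3[A^*,[A,g]]$ are tame, and $[A^*,g]=\cO(\beta^{-2})$. Proposition \ref{p:division}(1), with exponent $\e/2$, gives (2).

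Since $J=[A,A^*]g+[A^*A,g]$, we have
\[
1-J=Y_0-[A,g]A^*-[A^*,[A,g]]-[A^*,g]A.
\]
The last three terms have quotients of norm $\cO(N^\e)$. This follows from Proposition \ref{p:division}(2), from Proposition \ref{p:division}(1), and by inspection, respectively.

Finally, $Y_0T_N\zeta=T_Na+\cO(N^{-1}\beta^{-C})$, where $a=i\beta\zeta/(b+i\beta)$. If $\e$ is small, Lemmas \ref{l:wegner} and \ref{l:sublevel} verify the hypothesis of Proposition \ref{p:division}(3) for $Y_0$, with $\theta=N^{-2c}$ for some $c>0$. Apply it with exponent $\min(c,\e)$.
\end{proof}

\begin{prop}[\textbf{Overlap Bounds}]\label{p:overlap}
Let $d\ge2$, $M_0>0$ and $\eta_N\to0$. Uniformly for $z\in\cK$ and $N^{-M_0}\le\eta\le\eta_N$,
\[
\|\cD[1]\|\lesssim N^{1-\kappa},\qquad\sigma=(1+o(1))s_N(z)^2,\qquad\nu\ge N^c,\qquad\tau=o(N^{d/2}\nu).
\]
\end{prop}

\begin{proof}
Take $M$ much larger than $M_0+d$, so that the remainders in all quotients can be ignored. The first bound follows from \eqref{eq:basic} and Proposition \ref{p:division}(1) with $Y=1$.

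\emph{Large $\eta$.} By Proposition \ref{p:calc}, both $H$ and $\tilde H$ equal $T_N((|f_0-z|^2+\eta^2)^{-1})+\cO(N^{-1}\eta^{-C})$. So there is $\e_1\in(0,1/8)$ such that, for $\eta\ge\eta_1:=N^{-\e_1}$, the numbers $\sigma,m,\tau$ are given up to $\cO(N^{d-1/2})$ by $(N/2\pi)^d$ times the integrals over $X$ of
\[
\frac{\eta^2}{(|w|^2+\eta^2)^2},\qquad\frac{\eta^2}{|w|^2+\eta^2},\qquad\frac{\eta^2\bar w}{(|w|^2+\eta^2)^2},\qquad w=f_0-z.
\]
As $\eta\to0$ the first integral tends to $\pi\varrho(z)$. The other two are $\cO(\eta^2\log(1/\eta))$; for the third, use that the integrand is odd in $w$ and $\varrho$ is smooth. Since $\nu\ge\eta\sqrt\sigma$, this proves the proposition for $\eta\ge\eta_1$.

\emph{Small $\eta$.} Let $\eta\le\eta_1$, and let $\Pi_1$, $m_1$ be the values of $\Pi$, $m$ at $\eta_1$. Then $m\le m_1\lesssim N^d\eta_1^2\log N$. Apply Lemma \ref{l:g} with $\e<\min(\e_1,\kappa)$. By \eqref{eq:basic},
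\[
\|\cD[1-J]\|_2\lesssim N^{d/2-c}+N^\e\sqrt m=o(N^{d/2}).
\]
By \eqref{eq:ward},
\[
\Tr\cD[1]^*\cD[J]=\Tr(1-\Pi)B_1^\sharp+\Tr(1-\tilde\Pi)B_2^\sharp+o(1)=\Tr B^\sharp+o(N^d).
\]
Therefore $\sigma=\Tr B^\sharp+o(N^d+N^{d/2}\sqrt\sigma)$. The number $\Tr B^\sharp$ does not depend on $\eta$, and we already know $\sigma$ at $\eta=\eta_1$. This gives the asymptotics of $\sigma$ for all $\eta\le\eta_1$. For later use we record that
\begin{equation}\label{eq:record}
\Tr B^\sharp=(1+o(1))s_N(z)^2,\qquad m\gtrsim N^{d-1-\e}\quad\text{for every }\e>0.
\end{equation}
The second statement follows from \eqref{eq:ward}, since $|\Tr g(\Pi-\tilde\Pi)|\le2\|g\|m$.

Let $B$ be the quotient of $1$ from Proposition \ref{p:division}(1). Since $\|B_1\Pi^{1/2}\|_2^2\le\|B_1\|\|B_1\|_2\,\nu$, and similarly for $B_2$, \eqref{eq:basic} gives $N^d\lesssim N^{1-\kappa+d/2+\e}\nu$. As $d\ge2$, this yields $\nu\gtrsim N^{\kappa-\e}$.

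By \eqref{eq:ward}, $\tau=\Tr\Pi E(1-J)$. Since $\Pi EA=\Pi(1-\Pi)$ and $A\Pi E=\tilde\Pi(1-\tilde\Pi)$, we get
\[
|\tau|\lesssim\nu N^{d/2-c}+mN^\e.
\]
To bound $m$, use $\Pi(1-\Pi_1)\le(\eta/\eta_1)^2\Pi_1$ and $\eta\lesssim\nu N^{-d/2}$. These give
\[
m\le\nu\sqrt{m_1}+(\eta/\eta_1)^2m_1\lesssim\nu N^{d/2}\eta_1\log N.
\]
Hence $\tau=o(N^{d/2}\nu)$.
\end{proof}

\section{Setting up the Correlation Functions}\label{s:setup}

We now turn to general matrices, rescaled so that the eigenvalue spacing is of order one.

\begin{theorem}[\textbf{A Criterion for Ginibre Statistics}]\label{thm:criterion}
Let $A$ be an $n\times n$ matrix and $\delta,\eta>0$, all depending on $N$, with $n+\|A\|+\delta^{-1}\le N^C$. Let $\cD_z$, $m(z)$, $\nu(z)$, $\sigma(z)$, $\tau(z)$ be associated with $A-z$ and $\eta$ by Definition \ref{def:overlap}. Suppose that $m(0)=\eta^2/\delta^2$, that $\nu(0)\ge N^c$, and that locally uniformly in $z\in\C$
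\[
\|\cD_z[1]\|\to0,\qquad\sigma(z)\to1,\qquad\tau(z)=o(\nu(z)+\nu(0)).
\]
Then the correlation functions $\rho^{(k)}$ of $\Spec(A+\delta\cG)$ converge locally uniformly to \eqref{eq:gin}.
\end{theorem}

The proof occupies this section and the next. Quantities written without $z$ are taken at $z=0$. Estimates in scalar variables $z,w$ are locally uniform.

\subsection*{Coordinates on the graph}
The graph of $(A-z)/\eta$ can be written as a graph over that of $A/\eta$. To do this, put
\[
S(z)=(1-zE)^{-1}H^{1/2},\qquad\tilde S(z)=\tilde H^{1/2}(1-zE)^{-1},\qquad D(z)=z\eta\tilde H^{1/2}S(z).
\]
Direct computation gives
\begin{equation}\label{eq:graph}
\begin{aligned}
\eta S(z)&=\Pi^{1/2}+K^*D(z),&\qquad(A-z)S(z)&=K-\tilde\Pi^{1/2}D(z),\\
\eta\tilde S(z)&=\tilde\Pi^{1/2}+D(z)K^*,&\tilde S(z)(A-z)&=K-D(z)\Pi^{1/2},
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:divided}
\eta\tilde S(z)S(w)=\frac{D(z)-D(w)}{z-w}.
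\end{equation}
For a $k\times k$ matrix $T$ and a holomorphic $n\times n$ matrix function $F$, put
\[
F(T)=\frac1{2\pi i}\oint F(z)\otimes(z-T)^{-1}\dd z,\qquad A_T=A\otimes1-1\otimes T.
\]
This substitution is multiplicative in $F$. We usually omit identity factors in tensor products. Since $K^*K=1-\Pi$, $KK^*=1-\tilde\Pi$ and $K\Pi^{1/2}=\tilde\Pi^{1/2}K$, \eqref{eq:graph} implies
\begin{equation}\label{eq:polar}
\begin{aligned}
S(T')^*(\eta^2+A_{T'}^*A_T)S(T)&=1+D(T')^*D(T),\\
\tilde S(T)(\eta^2+A_TA_{T'}^*)\tilde S(T')^*&=1+D(T)D(T')^*.
\end{aligned}
\end{equation}

\begin{lemma}[\textbf{The Graph Moves Linearly}]\label{l:linear}
Let $D_1=\cD_0[1]$ and $\phi(z)=\Tr\Pi^{1/2}K^*D(z)$. On any fixed disc, $1-zE$ is invertible for large $N$, and
\begin{gather*}
\|D(z)\|\to0,\qquad D(z)=zD_1+o_2(1),\qquad\phi(z)=o(\nu),\\
\Pi_z=\Pi+\cO_2(1),\qquad\tilde\Pi_z=\tilde\Pi+\cO_2(1),\qquad m(z)=m+o(\nu).
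\end{gather*}
\end{lemma}

\begin{proof}
Where $1-zE$ is invertible, \eqref{eq:polar} gives
\[
H_z=S(1+D^*D)^{-1}S^*,\qquad\tilde H_z=\tilde S^*(1+DD^*)^{-1}\tilde S.
\]
By \eqref{eq:divided}, $\cD_z[1]$ therefore has the same singular values as $(1+DD^*)^{-1/2}D'(1+D^*D)^{-1/2}$, where $D'=\partial_zD$. In particular $\|D'\|\le(1+\|D\|^2)\|\cD_z[1]\|$. Integrating along rays from $D(0)=0$, we find that $\|D\|=o(1)$ up to the first pole of $(1-zE)^{-1}$. Such a pole would also be a pole of $D$, so the disc contains none.

It follows that $\|D'(z)\|_2^2=(1+o(1))\sigma(z)\to1$. On any circle centered at $0$, the mean of $\|D'-D_1\|_2^2$ equals the mean of $\|D'\|_2^2-\|D_1\|_2^2$, which tends to $0$. Cauchy's formula now gives $D(z)=zD_1+o_2(1)$.

By \eqref{eq:graph} and the formulas for $H_z$ and $\tilde H_z$, we get the statements about $\Pi_z$ and $\tilde\Pi_z$, together with $m(z)=m+2\re\phi(z)+\cO(1)$. In particular $\nu(z)=\nu+\cO(1)$. Since $\partial_zm(z)=\tau(z)$, we obtain $m(z)=m+o(\nu)$, so $\re\phi=o(\nu)$. As $\phi$ is holomorphic and $\phi(0)=0$, this implies $\phi=o(\nu)$.
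\end{proof}

Consequently, for bounded $k\times k$ matrices $T,T',Y$,
\begin{equation}\label{eq:lin}
\begin{gathered}
\Tr D(T')^*D(T)=\Tr T'^*T+o(1),\qquad\eta^2S(T')^*YS(T)=\Pi\otimes Y+\cO_2(1),\\
\Tr\eta^2S(T')^*YS(T)=m\Tr Y+o(\nu).
\end{gathered}
\end{equation}

\subsection*{An exact formula}
Fix $k$ and let $z_1,\dots,z_k$ range over a compact set. Let $Z$ be the diagonal matrix with these entries, and put $\Delta=\prod_{i<j}(z_i-z_j)$. Below, $c_k$ denotes positive constants depending only on $k$.

We identify $n\times k$ matrices $V$ with vectors in $\C^n\otimes\C^k$, so that $A_TV=AV-VT^{t}$. If $V^*V=1$, let $A^V$ be the compression of $A$ to the orthogonal complement of the range of $V$.

The partial Schur decomposition writes a matrix as $\left(\begin{smallmatrix}T^t&*\\0&M'\end{smallmatrix}\right)$ in an orthonormal basis beginning with the columns of $V$. Here $T$ is lower triangular with diagonal $Z$. Its Jacobian is $|\Delta|^2\prod_j|\det(M'-z_j)|^2$; see \cite[Section 4]{MO}. Integrating out the block $*$ gives
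\begin{gather*}
\rho^{(k)}=c_k|\Delta|^2\iint(\pi\delta^2)^{-nk}e^{-|A_TV|^2/\delta^2}F(V)\,\boldsymbol\delta(V^*V-1)\dd V\dd T,\\
F(V)=\E\prod_j|\det(A^V+\delta\cG-z_j)|^2.
\end{gather*}
Here $\boldsymbol\delta$ is the Dirac mass on Hermitian matrices, $\dd T$ is Lebesgue measure on the entries below the diagonal, and $\cG$ has size $n-k$.

Grela's duality formula \cite{Grela} (see also \cite[Corollary 2.5]{LZ}) expresses $F(V)$ as an integral over complex $k\times k$ matrices:
\[
F(V)=(\pi\delta^2)^{-k^2}\int e^{-\|\sX\|_2^2/\delta^2}\det\mathbf M_V(\sX)\dd\sX,\qquad
\mathbf M_V(\sX)=\begin{pmatrix}\sX&A^V_Z\\-(A^V_Z)^*&\sX^*\end{pmatrix}.
\]
Write $\sX=\eta\sX_0$ with $\sX_0=(1+Y/\nu)^{1/2}U$, where $Y>-\nu$ is Hermitian and $U$ is unitary. Since $\eta^2=m\delta^2$, we have $\delta^{-2k^2}\dd\sX=c_k(m/\nu)^{k^2}\dd Y\dd U$.

Let $\E_T$ denote expectation for a centered complex Gaussian vector $V$ with covariance $\delta^2(\eta^2+A_T^*A_T)^{-1}$. Put
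\[
\Xi=(m/\nu)(V^*V-1),\qquad\mathsf s=\prod_j|\det S(z_j)|^2.
\]
By \eqref{eq:polar}, on $\{V^*V=1\}$ the weight $(\pi\delta^2)^{-nk}e^{-|A_TV|^2/\delta^2}$ equals $e^{km}\mathsf s\det(1+D(T)^*D(T))^{-1}$ times the density of $V$. The factor $e^{km}$ cancels against $e^{-\|\sX\|_2^2/\delta^2}=e^{-km-m\Tr Y/\nu}$. We arrive at
\begin{equation}\label{eq:exact}
\begin{gathered}
\rho^{(k)}=c_k|\Delta|^2\iiint I(T,Y,U)\dd T\dd Y\dd U,\\
I(T,Y,U)=\frac{\mathsf s\,e^{-m\Tr Y/\nu}\,(m/\nu)^{2k^2}}{\det(1+D(T)^*D(T))}\;\E_T\big[\boldsymbol\delta(\Xi)\det\mathbf M_V(\sX)\big].
\end{gathered}
\end{equation}

\section{Convergence of the Correlation Functions}\label{s:limit}

We find the limit of $I$ and then dominate it. Twice we use the following consequence of the concavity of the logarithm: for $l\geq1$ and $t\geq0$,
\begin{equation}\label{eq:decay}
\|B\|_2\ge\tfrac12\ \text{ and }\ \|B\|^2\le\tfrac1{4l}\quad\Longrightarrow\quad\det(1+tB^*B)\ge\big(1+\tfrac t{4l}\big)^l.
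\end{equation}

\subsection*{The limit of the integrand}
Let $Y$ be bounded. Define $\mathbf M(\sX)$ like $\mathbf M_V(\sX)$, with $A$ in place of $A^V$. Put $Z'=\sX^{*-1}Z\sX^*$ and $Z''=\sX Z\sX^{-1}$, both of which equal $UZU^*+o(1)$. By \eqref{eq:polar},
\begin{align*}
S(Z')^*(\sX\sX^*+A_{Z'}^*A_Z)S(Z)&=1+\cE,&\cE&=D(Z')^*D(Z)+\tfrac{\eta^2}\nu S(Z')^*YS(Z),\\
\tilde S(Z)(\sX\sX^*+A_ZA_{Z''}^*)\tilde S(Z'')^*&=1+\tilde\cE,&\tilde\cE&=D(Z)D(Z'')^*+\tfrac{\eta^2}\nu\tilde S(Z)Y\tilde S(Z'')^*.
\end{align*}
Both $\cE$ and $\tilde\cE$ tend to $0$ in norm and are $\cO_2(1)$. Moreover $\cE=\nu^{-1}\Pi\otimes Y+o_2(1)$.

Taking a Schur complement gives $\mathsf s\det\mathbf M(\sX)=\det(1+\cE)$. Expand the logarithm to second order and use \eqref{eq:lin}. This yields
\begin{equation}\label{eq:fermion}
\mathsf s\,e^{-m\Tr Y/\nu}\det\mathbf M(\sX)=\exp\big(\Tr UZ^*U^*Z-\tfrac12\Tr Y^2+o(1)\big).
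\end{equation}
The blocks of $\mathbf M(\sX)^{-1}$ are
\begin{align*}
G_{11}&=\sX^*\tilde S(Z'')^*(1+\tilde\cE)^{-1}\tilde S(Z),&G_{12}&=-G_{11}A_Z\sX^{*-1},\\
G_{22}&=S(Z)(1+\cE)^{-1}S(Z')^*\sX,&G_{21}(\sX)&=-G_{12}(\sX^*)^*.
\end{align*}
Normalize them by
\[
L_{11}=\frac m\eta G_{11},\qquad L_{12}=\frac m\nu G_{12},\qquad L_{21}=\frac m\nu G_{21},\qquad L_{22}=\frac{m\eta}{\nu^2}G_{22}.
\]
When $V^*V=1$, Jacobi's formula for complementary minors gives
\begin{equation}\label{eq:jacobi}
(m/\nu)^{2k^2}\det\mathbf M_V(\sX)=\det\mathbf M(\sX)\,\mathcal J(V),\qquad\mathcal J(V)=\det\big((V\otimes1)^*L_{\alpha\beta}(V\otimes1)\big)_{\alpha,\beta=1}^2.
\end{equation}

Say that an operator $L$ on $\C^n\otimes\C^k$ has \emph{mean} $\ell\in\C^{k\times k}$ if $\delta^2S(w)^*LS(z)$ is $o_2(1)$ and its partial trace over $\C^n$ is $\ell+o(1)$, locally uniformly in $z,w$.

\begin{lemma}[\textbf{Means of the Blocks}]\label{l:means}
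The operators $L_{11}$, $L_{12}$, $L_{21}$, $L_{22}$ have means $U^*$, $0$, $0$, $U$, respectively.
\end{lemma}

\begin{proof}
For $L=L_{22}$, $L_{11}$ and $L_{12}$, the operator $\delta^2S(w)^*LS(z)$ equals, in this order,
\begin{gather*}
\nu^{-2}\,[\eta^2S(w)^*S(Z)]\,(1+\cE)^{-1}\,[\eta^2S(Z')^*S(z)]\,\sX_0,\\
\sX_0^*\,[\eta\tilde S(Z'')S(w)]^*\,(1+\tilde\cE)^{-1}\,[\eta\tilde S(Z)S(z)],\\
-\nu^{-1}\sX_0^*\,[\eta\tilde S(Z'')S(w)]^*\,\big[(1+\tilde\cE)^{-1}\tilde S(Z)A_Z\,\eta S(z)\big]\,\sX_0^{*-1}.
\end{gather*}

In the first line each bracket is $\Pi+\cO_2(1)$. So the product is $\cO_2(\nu^{-1})$, and it differs from $\nu^{-2}\Pi^2\otimes U$ by $o(1)$ in trace norm.

In the second line each bracket is $D_1+o_2(1)$, by \eqref{eq:divided} and Lemma \ref{l:linear}. So the product differs from $D_1^*D_1\otimes U^*$ by $o(1)$ in trace norm. Now use $\|D_1\|\to0$ and $\|D_1\|_2\to1$.

In the third line the first bracket is $\cO_2(1)$, and the second is $K\Pi^{1/2}+\cO_2(1)$ by \eqref{eq:graph}. So the product is $\cO_2(\nu^{-1})$, and replacing the second bracket by $K\Pi^{1/2}$ changes the partial trace by $\cO(\nu^{-1})$. By \eqref{eq:divided}, $\Tr[\eta\tilde S(z')S(w)]^*K\Pi^{1/2}$ is the complex conjugate of a divided difference of $\phi$, and is therefore $o(\nu)$. A contour integral in $z'$ shows that $L_{12}$ has mean $0$.

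The statement for $L_{21}$ follows by taking adjoints.
\end{proof}

Put $\omega=1+\|T\|$. On a fixed large circle, $\|(z-T)^{-1}\|\lesssim\omega^k$.

\begin{lemma}[\textbf{The Gaussian Integral}]\label{l:boson}
There is $c_0>0$ such that $|\E_T[\boldsymbol\delta(\Xi)\mathcal J]|\lesssim\omega^C$ for $\omega\le\nu^{c_0}$. For bounded $T$, this expectation converges to a constant $c_k$.
\end{lemma}

\begin{proof}
By \eqref{eq:polar} we may write $V=\delta S(T)\Gamma\mathbf g$, where $\mathbf g$ is a standard complex Gaussian vector and $\Gamma=(1+D(T)^*D(T))^{-1/2}$. We have $0\le\Gamma\le1$, and $1-\Gamma$ has trace norm $\cO(\omega^C)$.

Each entry of the matrix defining $\mathcal J$ has the form $v_a^*(L_{\alpha\beta})_{ij}v_b=\mathbf g^*R\mathbf g$, where $v_a$ are the columns of $V$. Insert the contour integrals for $S(T)$ and $S(T)^*$ and apply Lemma \ref{l:means}. If $\ell$ is the mean of $L_{\alpha\beta}$, we get
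\begin{equation}\label{eq:R}
\|R\|_2=o(\omega^C),\qquad\Tr R=\ell_{ij}1_{a=b}+o(\omega^C).
\end{equation}

For Hermitian $\Theta$ we have $\Tr\Theta^t\Xi=\mathbf g^*Q_\Theta\mathbf g-(m/\nu)\Tr\Theta$, where
\[
Q_\Theta=\nu^{-1}\eta^2\,\Gamma S(T)^*\Theta S(T)\Gamma.
\]
The operator $\eta S(T)\Gamma$ is a contraction, and it equals $\Pi^{1/2}+\cO_2(\omega^C)$. So if $c_0$ is small and $\omega\le\nu^{c_0}$,
\begin{equation}\label{eq:Q}
\|Q_\Theta\|\le\|\Theta\|/\nu,\qquad\|Q_\Theta\|_2=(1+o(1))\|\Theta\|_2.
\end{equation}
For bounded $T$ and $\Theta$, \eqref{eq:lin} also gives $\Tr Q_\Theta=(m/\nu)\Tr\Theta+o(1)$.

By Wick's formula, for Hermitian $Q$,
\[
\E\Big[e^{-i\mathbf g^*Q\mathbf g}\prod_j\mathbf g^*R_j\mathbf g\Big]=\frac1{\det(1+iQ)}\sum_{\text{permutations}}\ \prod_{\text{cycles}}\Tr\prod_{j\in\text{cycle}}R_j(1+iQ)^{-1}.
\]
A cycle of length one contributes $\Tr R_j+\cO(\|R_j\|_2\|Q\|_2)$. A longer cycle is bounded by $\prod\|R_j\|_2$. By \eqref{eq:decay}, \eqref{eq:R} and \eqref{eq:Q}, it follows that for any fixed $l$
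\[
|\E_T[e^{-i\Tr\Theta^t\Xi}\mathcal J]|\lesssim\omega^C(1+\|\Theta\|)^{-l}.
\]
For bounded $T$ and fixed $\Theta$, this expectation converges to
\[
e^{-\Tr\Theta^2/2}\det(1\otimes U^*)\det(1\otimes U)=e^{-\Tr\Theta^2/2}.
\]
Fourier inversion in $\Theta$ proves both statements.
\end{proof}

Combining \eqref{eq:lin}, \eqref{eq:fermion}, \eqref{eq:jacobi} and Lemma \ref{l:boson}, we obtain, for bounded $T$ and $Y$,
\begin{equation}\label{eq:Ilimit}
I(T,Y,U)=c_k\exp\big(-\|T\|_2^2+\Tr UZ^*U^*Z-\tfrac12\Tr Y^2\big)+o(1).
\end{equation}

\subsection*{Domination}

\begin{lemma}[\textbf{Tail in $Y$}]\label{l:tailY}
For all $T$, $U$ and $Y>-\nu$, we have $|I(T,Y,U)|\lesssim e^{-\|Y\|_2/4}I(T,0,1)$.
\end{lemma}

\begin{proof}
Let $\Pi^V$ and $\tilde\Pi^V$ be associated with $A^V_Z$ by Definition \ref{def:overlap}. Fischer's inequality, applied to $\mathbf M_V\mathbf M_V^*$, gives
\[
|\det\mathbf M_V(\sX)|^2\le(\det\mathbf M_V(\eta))^2\,\det(1+\nu^{-1}\tilde\Pi^VY)\,\det(1+\nu^{-1}\Pi^VU^*YU),
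\]
and $\det\mathbf M_V(\eta)>0$.

Extended by zero, $A^V$ differs from $A$ by a matrix of rank at most $2k$. So $\tilde\Pi^V$, extended by zero, differs from $\bigoplus_j\tilde\Pi_{z_j}$ by an operator of bounded rank and norm at most one. Consider
\[
\Psi(Y)=\log\det(1+\nu^{-1}\tilde\Pi^VY)-(m/\nu)\Tr Y.
\]
By Lemma \ref{l:linear}, $\Psi(Y)=-\frac12\Tr Y^2+o(1)$ for $\|Y\|_2\le1$, uniformly in $V$. Since $\Psi$ is concave and $\Psi(0)=0$, this implies $\Psi(Y)\le1-\|Y\|_2/4$ for all $Y>-\nu$. The other determinant is treated in the same way.
\end{proof}

\begin{lemma}[\textbf{Tail in $T$}]\label{l:tailT}
For every $l$, we have $I(T,0,1)\lesssim\omega^{-l}$.
\end{lemma}

\begin{proof}
We first show that, for every $l$,
\begin{equation}\label{eq:detlower}
\det(1+D(T)^*D(T))\gtrsim\omega^l.
\end{equation}
We may assume that $\omega$ is large. Choose $i>j$ maximizing $|T_{ij}|^{1/(i-j)}$. Then $|T_{ij}|\gtrsim\omega^{1/k}$. In terms of divided differences, the $(i,j)$ block of $D(T)$ is
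\[
\sum_{i=i_0>\dots>i_r=j}T_{i_0i_1}\cdots T_{i_{r-1}i_r}\,D[z_{i_0},\dots,z_{i_r}].
\]
By the choice of $(i,j)$, each coefficient has modulus at most $|T_{ij}|$. By Lemma \ref{l:linear}, the block therefore equals $T_{ij}(D_1+o_2(1))$. The singular values of $D(T)$ dominate those of a block, so \eqref{eq:detlower} follows from \eqref{eq:decay}.

By \eqref{eq:fermion} and \eqref{eq:jacobi}, it remains to show that $\E_T[\boldsymbol\delta(\Xi)\mathcal J]\lesssim\omega^C$ when $\sX=\eta$. Lemma \ref{l:boson} gives this for $\omega\le\nu^{c_0}$.

For $\omega>\nu^{c_0}$ we have $N\le\omega^C$, so polynomial losses in $N$ are harmless. Since $1\le m\le n$, we have $\delta\le\eta\le\delta\sqrt n$. As $\|\mathbf M(\eta)^{-1}\|\le\eta^{-1}$, it follows that $|\mathcal J|\le N^C$ on $\{V^*V=1\}$. The density of $V^*V$ at a positive matrix $\Sigma$ is proportional to
\[
(\det\Sigma)^{n-k}\int e^{-(|A_T(V\Sigma^{1/2})|^2+\eta^2\Tr\Sigma)/\delta^2}\,\boldsymbol\delta(V^*V-1)\dd V.
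\]
This changes by at most a factor $2$ on a ball of radius $(N\omega)^{-C}$ about $\Sigma=1$. Since its total integral is one, its value at $1$ is at most $(N\omega)^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By \eqref{eq:Ilimit} and Lemmas \ref{l:tailY} and \ref{l:tailT}, dominated convergence applies to \eqref{eq:exact}. Locally uniformly in $z_1,\dots,z_k$,
\[
\rho^{(k)}\longrightarrow c_k|\Delta|^2e^{-\|Z\|_2^2}\int_{\mathrm U(k)}e^{\Tr UZ^*U^*Z}\dd U.
\]
This limit does not depend on $A$, $\delta$ or $\eta$. The hypotheses hold for $A=0$, $\delta=1$, $\eta^2=n=N$, and in that case the limit is \eqref{eq:gin} by Ginibre's formula \cite{Ginibre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\cK$ to contain a neighborhood of the closure of $\{z_N\}$. Consider $m$ for $T_Nf-z_N$ as a function of $\eta$. At $\eta=\delta$, Proposition \ref{p:overlap} gives $m\ge\nu^2>1$. At $\eta=\delta\sqrt n$ we have $m\le n$. So $m=\eta^2/\delta^2$ for some $\eta\in[\delta,\delta\sqrt n]$, and this $\eta$ tends to $0$.

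Let $s=s_N(z_N)\asymp N^{d/2}$, and apply Theorem \ref{thm:criterion} to $s(T_Nf-z_N)$, $s\delta$ and $s\eta$. This rescaling preserves $m$ and $\nu$, and divides $\cD[1]$ and $\tau$ by $s$. Since $N^{1-\kappa}=o(s)$, all the hypotheses follow from Proposition \ref{p:overlap}.
\end{proof}

\section{General Random Perturbations}\label{s:general}

To prove Theorem \ref{thm:general} we split off a small Gaussian part of $\cW$, absorb the rest into the operator, and check the hypotheses of Theorem \ref{thm:criterion} again.

Let $A=T_Nf-z$ with $z\in\cK$. Fix $\e\le1/8$ and $c\le1/4$ for which Lemma \ref{l:g} and the first part of \eqref{eq:record} hold. Take all quotients to such high order that their remainders can be ignored. Let $\gamma>0$ be small, to be chosen last, and put
\[
t=N^{-\gamma},\qquad\sm=N^{d-1}.
\]
We write $x\preceq y$ if $|x|\le N^{C\gamma}y$ with probability $1-\cO(N^{-\infty})$, where $C$ does not depend on $\gamma$. The quantities whose expectations we take are deterministically bounded by powers of $N$, so such bounds pass to their moments.

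The first step is the reverse heat flow of \cite{EPRSY}.

\begin{lemma}[\textbf{A Gaussian Component}]\label{l:heat}
There is a random variable $\xi'$, depending on $N$, with $|\xi'|\le N^\gamma$ and the same moments of order at most two as $\xi$, for which the following holds. If the entries of $\cW'$ are independent copies of $\xi'$, independent of $\cG$, then the total variation distance between $\cW$ and $\sqrt{1-t}\,\cW'+\sqrt t\,\cG$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\partial\bar\partial$ on $\C$, so that $e^{t\mathcal L}$ adds a complex Gaussian of variance $t$. Put $u_t=\sum_{j<l}(-t\mathcal L)^ju/j!$. Differentiating in $t$ shows that $\|e^{t\mathcal L}u_t-u\|_{L^1}=\cO(t^l)$. The moments of $u_t$ of order at most two are those of $\sqrt{1-t}\,\xi$.

By Definition \ref{def:random} and the inequalities of Markov and H\"older, the integral of $(1+|x|^2)|u_t|$ over the set where $u_t<0$ or $|x|>N^\gamma/4$ is $\cO(t^\infty)$. Discard this set and normalize. Then restore the moments by a real affine map within $\cO(t^\infty)$ of the identity. Define $\sqrt{1-t}\,\xi'$ to have the resulting law. These changes move $e^{t\mathcal L}u_t$ by $\cO(t^\infty)$ in $L^1$. It remains to choose $l$ so that $n^2t^l\to0$.
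\end{proof}

Let $W$ be either $\cG$ or a matrix with independent centered entries bounded by $N^\gamma$. Put
\[
\delta_1=\delta\sqrt{1-t},\qquad A'=A+\delta_1W,\qquad\eta_-=N^{-2\gamma}\delta\sqrt\sm.
\]
Primes on the objects of Definition \ref{def:overlap} mean that they are associated with $A'$. We let $\eta_-\le\eta\le\delta\sqrt n$, and note that $\delta\sqrt n\lesssim N^{-1}$.

Let $\sP$ and $\tilde\sP$ be the spectral projectors of $A^*A$ and $AA^*$ on $[0,N^{-1}]$. Since $A^*A\ge T_N|f_0-z|^2-C/N$, the min-max principle and Jensen's inequality give
\[
\rank\tilde\sP=\rank\sP\lesssim\Tr e^{-NT_N|f_0-z|^2}\le\Tr T_N\big(e^{-N|f_0-z|^2}\big)\lesssim\sm.
\]

\begin{lemma}[\textbf{Stability}]\label{l:stable}
We have $m'\preceq\sm$, $\|\cD'[1]\|\preceq N^{1-\kappa}$, $\sigma'\preceq N^{d+2\e}$, and $\|\cD'[1-J]\|_2\preceq N^{d/2-c}$.
\end{lemma}

\begin{proof}
Hoeffding's inequality and a net argument \cite[Section 4.4]{Vershynin} give
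\begin{equation}\label{eq:hoeffding}
\|V_1^*WV_2\|\preceq\sqrt r
\end{equation}
for deterministic isometries $V_1,V_2$ with at most $r$ columns. In particular $\|A\Pi'^{1/2}\|\le\eta+\delta\|W\|\preceq N^{-1}$, and so $\|(1-\sP)\Pi'^{1/2}\|\preceq N^{-1/2}$.

Put $\Lambda=\sP+N^{-1/2}(1-\sP)$. Then $\|\Lambda^{-1}\Pi'^{1/2}\|\preceq1$ and $\|\Lambda\|_2^2\lesssim\sm$. The same holds with tildes. This proves $m'\preceq\sm$.

For any deterministic matrix $B$,
\[
\cD'[AB]=K'B\Pi'^{1/2}-(\delta_1/\eta)\,\tilde\Pi'^{1/2}WB\Pi'^{1/2}.
\]
By \eqref{eq:hoeffding},
\[
\|\tilde\Lambda WB\Lambda\|\le\|\tilde\sP WB\sP\|+3N^{-1/2}\|W\|\|B\|\preceq\sqrt\sm\,\|B\|.
\]
Applying \eqref{eq:hoeffding} with $r=1$ to the singular vectors of $\tilde\Lambda$ and $B\Lambda$, we also get $\|\tilde\Lambda WB\Lambda\|_2\preceq\sqrt\sm\,\|B\Lambda\|_2$. Since $\delta/\eta\preceq\sm^{-1/2}$, we conclude that
\[
\|\cD'[AB]\|\preceq\|B\|,\qquad\|\cD'[AB]\|_2\preceq\min\big(\|B\|_2,\sqrt\sm\,\|B\|\big).
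\]
The same bounds hold for $\cD'[BA]$. Apply them to the quotients of $1$ and of $1-J$.
\end{proof}

Let $m_\cG$, $\sigma_\cG$, $\tau_\cG$ be the expectations of $m'$, $\sigma'$, $\tau'$ when $W=\cG$.

\begin{lemma}[\textbf{Gaussian Averages}]\label{l:averages}
For $W=\cG$,
\[
\sigma_\cG=(1+o(1))s_N(z)^2,\qquad\tau_\cG\preceq\sqrt\sm\,N^{d/2-c},\qquad\E\big[m'+\delta^2m'^2/\eta^2\big]\ge N^{-\gamma}\sm.
\]
\end{lemma}

\begin{proof}
For real $s$, the law of $A'$ is invariant under $A'\mapsto e^{isAA^*}A'e^{-isA^*A}$. So both $F=\E[E']$ and $F=\E[\Pi'E']$ satisfy $A^*AF=FAA^*$, and hence $\Tr FJ=0$.

The second choice of $F$ gives
\[
|\tau_\cG|=|\E\Tr\Pi'^{1/2}K'^*\cD'[1-J]|\preceq\sqrt\sm\,N^{d/2-c}.
\]
For the first choice, differentiate $\Tr FJ=0$ in $\bar z$. We have $\partial_{\bar z}E'=-\eta^2H'\tilde H'$ and $\partial_{\bar z}J=[g,A]$, so
\begin{equation}\label{eq:ward2}
\E\Tr\cD'[1]^*\cD'[J]=\E\Tr E'[g,A].
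\end{equation}

The antiholomorphic derivative of $E'$ with respect to $A'$, in the direction $Y$, is $\eta^2H'Y^*\tilde H'$. Write $A=A'-\delta_1\cG$ and integrate by parts. For deterministic $B$ this gives
\begin{equation}\label{eq:ibp}
\E\Tr E'AB=\Tr B-\E\big[(1+\delta_1^2m'/\eta^2)\Tr\Pi'B\big].
\end{equation}
The same holds for $\E\Tr E'BA$, with $\tilde\Pi'$ in place of $\Pi'$. So the right side of \eqref{eq:ward2} differs from $\Tr B^\sharp$ by an amount $\preceq\sqrt\sm\,N^{d/2+\e}$. By Lemma \ref{l:stable}, the left side differs from $\sigma_\cG$ by an amount $\preceq N^{d/2-c}\sqrt{\sigma_\cG}$. For small $\gamma$, \eqref{eq:record} now gives the asymptotics of $\sigma_\cG$.

Finally, let $B=\eta_0^2(A^*A+\eta_0^2)^{-1}$ in \eqref{eq:ibp}, with $\eta_0=\eta/n$. The left side has modulus at most one, and $0\le\Tr\Pi'B\le m'$. By \eqref{eq:record}, $\Tr B\gtrsim N^{-\gamma/2}\sm$. This proves the last inequality.
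\end{proof}

\begin{lemma}[\textbf{Comparison}]\label{l:compare}
For $W=\cW'$ and for $W=\cG$,
\[
m'-m_\cG\preceq1,\qquad\tau'-\tau_\cG\preceq N^{d/2+\e},\qquad\sigma'-\sigma_\cG\preceq\sm^{-1/2}N^{d+2\e}.
\]
\end{lemma}

\begin{proof}
Condition the Gaussian entries to have modulus at most $N^\gamma$. This changes their law, and their moments, by $\cO(N^{-\infty})$. So we may work with bounded entries. Put
\[
\mathbf R=\begin{pmatrix}\eta&A'\\-A'^*&\eta\end{pmatrix}^{-1}=\begin{pmatrix}\eta\tilde H'&-E'^*\\E'&\eta H'\end{pmatrix},\qquad\mathbf Y=\mathbf R\begin{pmatrix}0&1\\0&0\end{pmatrix}\mathbf R.
\]
Then $m'=\frac\eta2\Tr\mathbf R$, $\tau'=\frac\eta2\Tr\mathbf Y$ and $\sigma'=\eta^2\|\mathbf Y\|_2^2$. Also $\|\mathbf R\|\le\eta^{-1}$, and $\delta^2\|\mathbf R\|_2^2=2\delta^2m'/\eta^2\preceq1$.

Change the entry $W_{ab}$ by $x$, where $|x|\le2N^\gamma$. This adds $\Upsilon=\delta_1(xe_ae_b^*-\bar xe_be_a^*)$ to $\mathbf R^{-1}$, with $e_a$ in the first copy of $\C^n$ and $e_b$ in the second. So $\mathbf R$ and $\mathbf Y$ become
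\[
(1+\mathbf R\Upsilon)^{-1}\mathbf R\qquad\text{and}\qquad(1+\mathbf R\Upsilon)^{-1}\mathbf Y(1+\Upsilon\mathbf R)^{-1}.
\]
Expand in Neumann series. These converge, because $N^\gamma\delta/\eta\le N^{3\gamma-1/2}$.

In $\Tr\mathbf R$, $\Tr\mathbf Y$ and $\|\mathbf Y\|_2^2$, each coefficient of degree $j\ge1$ in $(x,\bar x)$ is $\delta_1^j$ times a signed sum of at most $C^j$ products
\[
\prod_{i=1}^j(L_i)_{c_ic_i'},\qquad c_i,c_i'\in\{a,b\}.
\]
The $L_i$ are nonempty words in $\mathbf R$, $\mathbf Y$ and their adjoints. Together they contain $j$ resolvents and, in the three cases, one further resolvent, one factor $\mathbf Y$, or the two factors $\mathbf Y,\mathbf Y^*$.

The index pairs $aa$ and $bb$ occur equally often in each product. So Cauchy--Schwarz bounds its $\ell^2$ norm in $(a,b)$ by a product of norms of the $L_i$, of which at most four are Hilbert--Schmidt norms and the rest are operator norms. For $j\ge3$ the same is true of its $\ell^1$ norm. Indeed, we can then select two off-diagonal entries, or one entry of each kind, or two entries $aa$ and two entries $bb$.

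In a word containing $\mathbf Y$ or $\mathbf Y^*$, we put the Hilbert--Schmidt norm on that factor. For $m'$, $\tau'$, $\sigma'$ the resulting bounds are
\[
\Phi\,(\delta\|\mathbf R\|_2)^l(\delta/\eta)^{j-l},\qquad\Phi=1,\ \sqrt{\sigma'},\ \sigma',
\]
where $l\le\min(4,j)$, and $l\le j-1$ in the last case. Multiply by $(CN^\gamma)^j$, sum over $j$, and use Lemma \ref{l:stable}. We find that the right sides in the statement bound two things:
\begin{itemize}
\item the $\ell^2$ norm, in $(a,b)$, of the largest change caused by altering $W_{ab}$;
\item the $\ell^1$ norm, in $(a,b)$, of the terms of degree at least three.
\end{itemize}

By the first bound and the moment form of the Efron--Stein inequality \cite[Theorem 2]{BBLM}, each quantity lies within the stated distance of its own expectation.

To compare expectations, let each entry independently be a copy of $\xi'$ with probability $\theta$, and Gaussian otherwise, as in \cite{KY}. The $\theta$-derivative of an expectation is the sum over $(a,b)$ of the difference between resampling $W_{ab}$ from the two laws. Terms of degree at most two cancel up to $\cO(N^{-\infty})$, because the moments match. The second bound controls the rest.
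\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{l:heat} it suffices to treat $A'+\delta\sqrt t\,\cG$ with $W=\cW'$. The quantities $m'$, $\sigma'$, $\tau'$ and $\|\cD'[1]\|$ are Lipschitz in $(z,\eta)$, with constants polynomial in $N$. By a union bound over a fine net, the estimates above hold for all $z\in\cK$ and $\eta\in[\eta_-,\delta\sqrt n]$ at once, with probability $1-\cO(N^{-\infty})$. For small $\gamma$ they give
\begin{equation}\label{eq:final}
\|\cD'[1]\|=o(N^{d/2}),\qquad\sigma'=(1+o(1))s_N(z)^2,\qquad\tau'\preceq\sqrt\sm\,N^{d/2-c}.
\end{equation}

Now take $z=z_N$ and put $y(\eta)=\delta^2m'/\eta^2$. For $W=\cG$, Lemma \ref{l:averages} gives $\E[y+y^2]\ge N^{3\gamma}$ at $\eta=\eta_-$. By Lemma \ref{l:compare}, it follows that $y(\eta_-)\gtrsim N^{3\gamma/2}$ for $W=\cW'$. Since $y(\delta\sqrt n)\le1$, there is $\eta$ with $m'=\eta^2/(t\delta^2)$.

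For this $\eta$ we have $m'\ge N^{-4\gamma}\sm$ and $\eta\preceq\delta\sqrt\sm$. Hence
\[
\|(1-\sP)\Pi'^{1/2}\|_2\le N^{1/2}\|A\Pi'^{1/2}\|_2\le N^{1/2}\big(\eta\sqrt n+\delta\|W\|\sqrt{m'}\big)\preceq(\sm/N)^{1/2}.
\]
So $\Tr\sP\Pi'\ge m'/2$, and
\[
\nu'\ge\frac{\Tr\sP\Pi'}{\sqrt{\rank\sP}}\gtrsim N^{-4\gamma}\sqrt\sm.
\]

Fix $\gamma$ small compared with $c$ and $\kappa$, and rescale by $s_N(z_N)$. The last bound and \eqref{eq:final} verify the hypotheses of Theorem \ref{thm:criterion} for $A'$ and the coupling constant $\delta\sqrt t$. They hold with deterministic rates, on events of probability tending to one. So for any sequence of values of $\cW'$ in these events, the conditional law of the rescaled spectrum converges to the Ginibre process. Averaging over $\cW'$ finishes the proof.
\end{proof}

\begin{prop}
Theorem \ref{thm:intro} follows from Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
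Write $f=p+iq$ and $H_p=\{p,\cdot\}$. In the bundle of $(2d+1)$-jets of maps $X\to\R^2$, consider the set
\[
\{dp\ne0,\quad H_p^jq=0\ \text{ for }1\le j\le2d+1\}.
\]
Where $dp\neq0$, these equations are linear and independent in the jet of $q$. So they define a submanifold of codimension $2d+1>\dim_\R X$. By Thom's transversality theorem, the jets of a residual set of $f$ avoid it. For such $f$, every regular value in $f(X)$ is a bulk value, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} I. Afanasiev, M. Shcherbina, and T. Shcherbina, \emph{Universality of the second correlation function of the deformed Ginibre ensemble}, arXiv:2405.00617.

\bibitem{Anderson} R. F. V. Anderson, \emph{The Weyl functional calculus}, J. Funct. Anal., 4 (1969).

\bibitem{Bertoni} N. Bertoni, \emph{A probabilistic Weyl law for quantized tori with random potentials}, arXiv:2611.36359.

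\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi, and P. Massart, \emph{Moment inequalities for functions of independent random variables}, Ann. Probab., 33 (2005).

\bibitem{Charles} L. Charles, \emph{Berezin--Toeplitz operators, a semi-classical approach}, Comm. Math. Phys., 239 (2003).

\bibitem{CZ} T. J. Christiansen and M. Zworski, \emph{Probabilistic Weyl laws for quantized tori}, Comm. Math. Phys., 299 (2010).

\bibitem{EPRSY} L. Erd\H os, S. P\'ech\'e, J. A. Ram\'irez, B. Schlein, and H.-T. Yau, \emph{Bulk universality for Wigner matrices}, Comm. Pure Appl. Math., 63 (2010).

\bibitem{Ginibre} J. Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys., 6 (1965).

\bibitem{Grela} J. Grela, \emph{Diffusion method in random matrix theory}, J. Phys. A, 49 (2016).

\bibitem{Hager} M. Hager, \emph{Instabilit\'e spectrale semiclassique pour des op\'erateurs non-autoadjoints I: un mod\`ele}, Ann. Fac. Sci. Toulouse Math., 15 (2006).

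\bibitem{HS} M. Hager and J. Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann., 342 (2008).

\bibitem{Han} Y. Han, \emph{Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices}, arXiv:2612.04018.

\bibitem{KY} A. Knowles and J. Yin, \emph{Anisotropic local laws for random matrices}, Probab. Theory Related Fields, 169 (2017).

\bibitem{Kohn} J. J. Kohn, \emph{Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math., 142 (1979).

\bibitem{Floch} Y. Le Floch, \emph{A Brief Introduction to Berezin--Toeplitz Operators on Compact K\"ahler Manifolds}, Springer, 2018.

\bibitem{LZ} D.-Z. Liu and L. Zhang, \emph{Phase transition of eigenvalues in deformed Ginibre ensembles}, arXiv:2204.13171.

\bibitem{MO} A. Maltsev and M. Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, Probab. Theory Related Fields (2024), arXiv:2310.11429.

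\bibitem{Noel} L. No\"el, \emph{Probabilistic Weyl law for twisted Toeplitz matrices with rough symbols}, arXiv:2604.07370.

\bibitem{NV} S. Nonnenmacher and M. Vogel, \emph{Local eigenvalue statistics of one-dimensional random nonselfadjoint pseudodifferential operators}, J. Eur. Math. Soc., 23 (2021).

\bibitem{Oltman} I. Oltman, \emph{A probabilistic Weyl-law for perturbed Berezin--Toeplitz operators}, arXiv:2207.09599.

\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math., 137 (1976).

\bibitem{Vershynin} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\bibitem{Vogel2} M. Vogel, \emph{Two point eigenvalue correlation for a class of non-selfadjoint operators under random perturbations}, arXiv:1412.0414.

\bibitem{Vogel} M. Vogel, \emph{Almost sure Weyl law for quantized tori}, Comm. Math. Phys., 378 (2020).

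\bibitem{Zhang} L. Zhang, \emph{Bulk universality for deformed GinUEs}, arXiv:2403.16120.

\end{thebibliography}

\end{document}
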